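# Lagrangian mean curvature flow out of cones and edges: existence, uniqueness and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a compact Lagrangian in a Kähler–Einstein manifold that is singular along a submanifold $S$, with arbitrary regular Lagrangian cones in the transverse directions. We assume only $C^1$ convergence to the cones, with no rate. We prove that the Lagrangian mean curvature flows that start from $L$ and satisfy $|A|^2\le K/t$ correspond bijectively to the continuous families of self-expanders asymptotic to these cones. This extends Ghosh's theorem on isolated singularities modelled on unions of special Lagrangian cones. As applications, we desingularise clean self-intersections by the flow and classify the flows out of Lagrangians with creases.

## 1. Introduction

### 1.1 Previous results

Joyce [J, Problem 3.14] asked for a Lagrangian mean curvature flow that resolves a transverse double point by a Joyce–Lee–Tsui expander [JLT]. Begley and Moore [BM] constructed such a flow.

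The strongest result known to us is due to Ghosh [G]. He considers a compact Lagrangian in a Calabi–Yau manifold with finitely many conical singular points. Each cone is a union of special Lagrangian cones and is approached at a power rate, with all derivatives. Given expanders asymptotic to the cones, he constructs a flow modelled on them. It is unique among flows that extend a-smoothly to the parabolic blow-up of spacetime, a condition that includes a power rate of convergence to the expanders.

For hypersurfaces, flows out of isolated conical singularities are studied in [CDS] and [C]. There are analogous constructions for Ricci flow from conical points [GS, CHL] and from edges [La].

### 1.2 Definitions

Let $(X,g,J,\omega)$ be Kähler–Einstein of complex dimension $m\ge1$. All immersions are proper unless stated otherwise. Their domains may be disconnected or non-orientable, and immersions that differ by a diffeomorphism are identified. We write $|P|$ for the image of an immersion $P$.

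If $x_j\to x$ and $r_j\to0$, *rescaling at* $(x_j,r_j)$ means applying $r_j^{-1}\exp_{x_j}^{-1}$, followed by parallel transport to $T_xX$, and dividing time by $r_j^2$.

Let $S\subset X$ be a closed smooth isotropic submanifold. Its components may have different dimensions $k<m$. For $y\in S$ put
$$W_y=(T_yS\oplus JT_yS)^\perp\cong\mathbb C^n,\qquad n=m-k.$$
A *regular Lagrangian cone* in $\mathbb C^n$ is the cone over a nonempty closed smooth embedded Legendrian submanifold of the unit sphere, called its link.

**Definition 1.** A compact set $L\supset S$ is an *edge-singular Lagrangian* if the following hold.

- $L\setminus S$ is an embedded $C^1$ Lagrangian submanifold.
- There are regular Lagrangian cones $C_y\subset W_y$ whose links depend continuously on $y\in S$ in the $C^\infty$ topology.
- Whenever $y_j\to y$ in $S$ and $r_j\to0$, the rescalings of $L$ at $(y_j,r_j)$ converge to $\mathbf C_y:=T_yS\times C_y$ in $C^1_{\rm loc}$ away from $T_yS$, with multiplicity one.

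Isolated conical singularities are the case $\dim S=0$.

**Definition 2.** A *flow* is a smooth family $F_t:M\to X$, $0<t\le T$, of Lagrangian immersions with $\partial_tF=H$. We write $g_t$ for the induced metric and $\mu_t$ for the area measure on $X$. The flow is *$K$-tame* if $|A|^2\le K/t$, and *tame* if this holds for some $K$. It *starts from* a closed set $Z$ if $|F_t|\to Z$ in Hausdorff distance and
$$\limsup_{t\to0}\int\phi\,d\mu_t\le\int_Z\phi\,d\mathcal H^m\qquad\text{for all }0\le\phi\in C_c(X).$$

The flows of [BM] and [G] are tame and start from the given Lagrangian in this sense.

**Definition 3.** An *expander for* a regular Lagrangian cone $C$ is a Lagrangian immersion $E$ with $H=x^\perp/2$ and bounded second fundamental form, such that $\sqrt t\,E$ starts from $C$. This includes all expanders asymptotic to $C$ in the usual sense.

An *expander field* for $L$ is a family $(E_y)_{y\in S}$ of expanders for the cones $C_y$, with uniformly bounded second fundamental forms, that is continuous in $y$ for local smooth convergence. Put $\mathbf E_y=T_yS\times E_y$.

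A flow is *modelled on* the field if the rescalings of $F_{t_j}$ at $(y_j,\sqrt{t_j})$ converge smoothly to $\mathbf E_y$ whenever $y_j\to y$ in $S$ and $t_j\to0$.

### 1.3 Results

**Theorem A.** *Let $L$ be an edge-singular Lagrangian in a Kähler–Einstein manifold.*

1. *(Existence.) For every expander field there is a tame flow that starts from $L$ and is modelled on it.*
2. *(Uniqueness.) Two tame flows that start from $L$ and are modelled on the same field coincide. Two fields that agree at one point of each component of $S$ are equal.*
3. *(Classification.) Every tame flow starting from $L$ is modelled on an expander field.*
4. *Every such flow converges to $L$ as varifolds, in $C^1_{\rm loc}(X\setminus S)$, and smoothly wherever $L\setminus S$ is smooth. If all $E_y$ are embedded, then $F_t$ is embedded for small $t$.*

*Thus germs at $t=0$ of tame flows starting from $L$ correspond bijectively to expander fields.*

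Compared with [G], the following points are new.

- The singular set may have any dimension less than $m$.
- The cones need not be special Lagrangian, and their links may have nonzero Maslov class. For example, the theorem applies to the expanders of Lee–Wang [LW].
- No rate of convergence is assumed, $L\setminus S$ need only be $C^1$, and $X$ need only be Kähler–Einstein.
- Uniqueness holds among all tame flows with the given expanders, with no rate or expansion at $t=0$.
- The construction accounts for every tame flow.

Under Ghosh's hypotheses our flow equals his by part 2, so it has the finer asymptotics proved in [G]. We do not reprove those asymptotics, and we do not decide which cones admit expanders.

Part 3 rests on the following theorem, which has no exactness or Maslov class hypothesis.

**Theorem B.** *Every tame flow in $\mathbb C^n$ starting from a regular Lagrangian cone $C$ is $\sqrt t\,E$ for an expander $E$ for $C$.*

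Suppose $L$ is the image of a smooth compact Lagrangian immersion whose only multiple points are clean intersections of two sheets along $S$. An ordering of the sheets at $y$ determines angles $\phi_l\in(0,\pi)$ such that $C_y=\mathbb R^n\cup\operatorname{diag}(e^{i\phi_1},\dots,e^{i\phi_n})\mathbb R^n$ in a unitary basis.

**Corollary 1 (clean intersections).** *Let $S_0$ be a union of components of $S$ along which the sheets are ordered continuously, with $\sum\phi_l<\pi$. There is a unique tame flow from $L$ that is modelled on the Joyce–Lee–Tsui expanders along $S_0$ and on the two static planes along $S\setminus S_0$.*

**Corollary 2 (creases).** *Suppose that $\dim S=m-1$, and that locally along $S$ the set $L$ is a finite union of $C^1$ Lagrangian sheets with boundary $S$ and distinct tangent half-planes. Then tame flows from $L$ correspond bijectively to the partitions of the sheets into pairs that are locally constant along $S$. In particular, if there are two sheets, there is exactly one tame flow, whatever the angle of the crease.*

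**Corollary 3 (uniqueness without a curvature bound).** *Let $(E_y)$ be a field of embedded expanders, and let $F$ be any flow starting from $L$. Suppose that the rescalings of $\mu_{t_j}$ at $(y_j,\sqrt{t_j})$ converge to the area measure of $\mathbf E_y$ whenever $y_j\to y$ in $S$ and $t_j\to0$. Then $F$ is the flow of Theorem A(1).*

### 1.4 Method

The difference of two nearby flows is a closed one-form. We show that it has a potential of size $O(t)$, which vanishes by the maximum principle. This is a nonlinear, parabolic counterpart of the local uniqueness theorem of Lotay–Neves [LN]. Together with blow-up arguments, it replaces the Fredholm theory of [G].

For existence we glue in expanders at a small scale, flow, and pass to a limit, as in [INS, BM]. For exact zero-Maslov flows, self-similarity is usually obtained from Neves's caloric function $\beta+2t\theta$ [N, BM]. That function is not available here. We use instead a localised form of Ilmanen's forward monotonicity formula; compare [DS].

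## 2. Preliminaries

We use $\omega(u,v)=g(Ju,v)$ and write the Ricci form as $\kappa\omega$. Flows in $X$ are considered at times $t\le1$ at which they lie in a fixed compact neighbourhood of $L$. The letter $c$ denotes constants that may change from line to line. Statements about flows starting from the cones $\mathbf C_y$ do not involve $L$, so they also apply to any single regular cone.

For a totally real immersion $P$ of dimension $m$, the normalised complex wedge product of a tangent frame is a unit section $\xi$ of $P^*\Lambda^m_{\mathbb C}TX$, defined up to sign. The bundle $\Lambda^m_{\mathbb C}TX$ has curvature $-i\kappa\omega$. Define a one-form $\alpha$ by $\nabla\xi=i\alpha\otimes\xi$. Then
$$d\alpha=-\kappa P^*\omega,\qquad\text{and}\qquad \alpha(Y)=\omega(dP(Y),H)\ \text{ if $P$ is Lagrangian.}\tag{2.1}$$

Smooth convergence $P_j\to P$ means that there are embeddings $\phi_j$ of an exhaustion of the domain of $P$ with $P_j\circ\phi_j\to P$ in $C^\infty_{\rm loc}$. We also require that the $P_j$-preimage of each fixed ball eventually lies in the $\phi_j$-image of a fixed compact set. For flows, $\phi_j$ is independent of time.

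We use the following standard results.

- Compact mean curvature flows in $X$ preserve the Lagrangian condition, and continue while they stay in a compact set with $|A|$ bounded. If $|A|^2\le K/t$ on $(s,T]$, then $|\nabla^lA|\le c_lt^{-(l+1)/2}$ for $t\ge2s$. Such bounds hold down to $t=s>0$ if they hold at $t=s$. See [Sm].
- Immersions with locally uniform bounds on area and on all $|\nabla^lA|$ subconverge smoothly [Br].
- Complete mean curvature flows in Euclidean space with bounded second fundamental form are determined by their initial immersion [CY].

If $|A|^2\le K/t$, integrating $|H|$ gives
$$d(F_t(a),F_s(a))\le2\sqrt{mKt}\qquad(s\le t).\tag{2.2}$$
For any flow, the first variation formula gives
$$\frac d{dt}\int\phi\,d\mu_t\le m\|\nabla^2\phi\|_\infty\,\mu_t(\operatorname{spt}\phi),\qquad \mu_t(B_{\rho/2}(x))\le8\mu_s(B_\rho(x)).\tag{2.3}$$
Here $0\le\phi\in C_c^2$ and $0\le t-s\le\rho^2/12m$. The radius $\rho$ is arbitrary in $\mathbb C^m$ and below a fixed constant in $X$. The second inequality uses the subsolution $\big(1-\rho^{-2}(d(x,\cdot)^2+3m(t-s))\big)_+^3$.

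**Lemma 2.1.** *Let $F^j$ be flows on $(s_j,T]$ with $|A|^2\le K/t$ and $s_j\to0$. They may lie in $X$, in $\mathbb C^m$, or in rescalings of $X$ converging to $\mathbb C^m$. Suppose their initial data converge to $Z$ locally in the Hausdorff sense, and that the upper limit of the initial area measures is at most the Radon measure $\mathcal H^m|_Z$. Then a subsequence converges smoothly to a $K$-tame flow starting from $Z$.*

The initial data are the slices at time $s_j$ if $s_j>0$, and the sets from which the flows start if $s_j=0$.

*Proof.* By (2.3) the areas are locally bounded, so the slices at time $T$ subconverge. The curvature estimates extend the convergence to all positive times. The two conditions in Definition 2 follow by passing to the limit in (2.2) and in the integrated form of (2.3). ∎

**Lemma 2.2.** *(a) A tame flow starting from a Lagrangian plane is that static plane, with multiplicity one.*

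*(b) A tame flow starting from $\mathbf C_y$ is the product of $T_yS$ with a tame flow in $W_y$ starting from $C_y$.*

*Proof.* We have $(\partial_t-\Delta)(|F-z|^2+2mt)=0$. For a flow starting from $Z$, the maximum principle therefore gives
$$|F_t(a)-z|^2\ge\rho^2-2mt\qquad\text{whenever }B_\rho(z)\cap Z=\emptyset.\tag{2.4}$$
Letting $\rho\to\infty$ shows that the flow stays in every closed half-space containing $Z$.

In (a), each $F_t$ is therefore a covering of the plane. Its degree is one by the area condition.

In (b), the flow stays in $T_yS\oplus W_y$, the symplectic complement of $T_yS$. Every Lagrangian subspace of this space contains $T_yS$. So each constant vector $v\in T_yS$ defines a complete parallel tangent field, with $A(v,\cdot)=0$. This field is the gradient of $\langle F,v\rangle$. It is independent of time because $\langle H,v\rangle=0$ and $\partial_tg_t(v,\cdot)=0$. The flows of these fields give the splitting. ∎

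**Lemma 2.3.** *Let $r_j\to0$ and $d(x_j,L)=O(r_j)$. Along a subsequence, the rescalings of $L$ at $(x_j,r_j)$ converge, locally in the Hausdorff sense and as measures, in one of two ways.*

- *Edge case: $d(x_j,S)=O(r_j)$, and the limit is a translate of some $\mathbf C_y$.*
- *Flat case: $d(x_j,S)/r_j\to\infty$, the limit is a Lagrangian plane, and the convergence is in $C^1_{\rm loc}$.*

*The same dichotomy holds for translates $\mathbf C_{y_j}-x_j$ with $d(x_j,\mathbf C_{y_j})$ bounded.*

*Proof.* In the edge case we only have to exclude concentration of area on $S$. By Definition 1 and compactness of $S$, the part of $L\cap B_{2\rho}(y)$ at distance at least $\rho/2$ from $S$ has area at most $c\rho^m$ for small $\rho$. Covering and summing over dyadic scales gives
$$\mathcal H^m\big(L\cap B_r(y)\cap\{d(\cdot,S)\le\rho\}\big)\le c\,r^k\rho^{m-k}\qquad(\rho\le r\ll1).$$

In the flat case, if $x_j$ stays away from $S$, use that $L\setminus S$ is $C^1$. Otherwise rescale first by $d(x_j,S)$. This gives $C^1$ convergence near a regular point of a cone, and further magnification gives the tangent plane there. The statement for translates follows in the same way from continuity of the links. ∎

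Given an expander field, the *model* of such a sequence is the corresponding translate of $\sqrt t\,\mathbf E_y$ in the edge case, and the static plane in the flat case. If a tame flow from $L$ is modelled on the field, then by Lemmas 2.1 and 2.2 its rescalings converge to the model in both cases.

The same three lemmas give the following, by contradiction.

**Lemma 2.4.** *Given $K$ and $\varepsilon>0$, there is $R$ with the following property. Every $K$-tame flow starting from any $\mathbf C_y$ is injective and satisfies $t|A|^2\le\varepsilon$ over the region $d(x,T_yS)\ge R\sqrt t$.* ∎

Let $\mathcal E_y(K)$ be the set of products $\mathbf E=T_yS\times E$, where $E$ is an expander for $C_y$ with $|A|^2\le K$. By Lemma 2.1, $\bigcup_y\mathcal E_y(K)$ is sequentially compact.

As a flow, $\sqrt t\,\mathbf E$ means $\sqrt t\,\mathbf E\circ\phi_t$, where $\phi_1=\mathrm{id}$ and $\phi_t$ is generated by $-x^\top/2t$. Every flow with $x^\perp=2tH$ has this form.

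Call an immersion *simple* if distinct points of its domain define distinct germs of submanifolds.

**Lemma 2.5.** *Each $\mathbf E\in\mathcal E_y(K)$ is real analytic and simple. If $Q$ is the time-one slice of a tame flow starting from $\mathbf C_y$ and $|Q|=|\mathbf E|$, then $Q=\mathbf E$.*

*Proof.* By Baire's theorem, on a dense open set $Q$ maps locally into a single sheet of $\mathbf E$. Hence $Q$ also satisfies $H=x^\perp/2$. Both immersions are minimal for the analytic metric $e^{|x|^2/2m}|dx|^2$, so both are analytic.

Let $\mathcal Z$ be the set of pairs $(a,b)$ such that the germ of $\mathbf E$ at $a$ equals the germ of $Q$ at $b$. It is closed by analyticity. Its projections to the two domains are proper local homeomorphisms, so their numbers of sheets are locally constant.

These numbers equal one over the region of Lemma 2.4. Every component of either domain reaches that region. Indeed, it splits by Lemma 2.2, and no expander is compact because $\Delta|x|^2=2n+|x^\perp|^2>0$. So both projections are bijective. Taking $Q=\mathbf E$ gives simplicity. ∎

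## 3. Rigidity

For a path $\gamma$ in $M$, let $\ell_t[\gamma]$ be the infimum of the $g_t$-lengths of paths homotopic to $\gamma$ with fixed endpoints. A flow has *short paths* if
$$\liminf_{t\to0}\sqrt t\,\ell_t[\gamma]=0\qquad\text{for every path }\gamma.$$

**Proposition 3.1.** *For each $K$ there is $\varepsilon>0$ with the following property. Let $F,\tilde F$ be $K$-tame flows on $(0,T]$, $T\le1$, in $\mathbb C^m$ or in our fixed compact subset of $X$. Suppose $F$ has short paths. Suppose also that*
$$\tilde F_t\circ\psi_t=\exp_{F_t}V_t,\qquad t^{-1/2}|V|+|\nabla V|\le\varepsilon,$$
*for smooth families of diffeomorphisms $\psi_t$ and normal fields $V_t$. Then $V=0$, so the flows coincide.*

*Proof.* Put $F'_t=\tilde F_t\circ\psi_t$. The curvature estimates for $F$ and $F'$ give $|\nabla^2V|\le ct^{-1/2}$. Comparing their normal velocities gives $|\nabla_tV|\le ct^{-1/2}$.

*Step 1: the flux form.* Let $G=\exp_F(\tau V)$ for $0\le\tau\le1$. Define a one-form and a function on $M$ by
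$$\eta(Y)=\int_0^1\omega(dG(Y),\partial_\tau G)\,d\tau,\qquad h=\int_0^1\omega(\partial_tG,\partial_\tau G)\,d\tau.$$
Then $|\eta|\le c|V|$ and $|h|\le ct^{-1/2}|V|$.

On $M\times(0,T]$ we have $F^*\omega=\alpha\wedge dt$ and $F'^*\omega=\alpha'\wedge dt$, by (2.1). The homotopy formula says $F'^*\omega-F^*\omega=-d(\eta+h\,dt)$. Hence, on $M$,
$$d\eta=0,\qquad\alpha'-\alpha=\partial_t\eta-dh.$$

Transport $\xi$ in parallel along the $\tau$-geodesics, obtaining a section $\xi_1$ along $F'$. Since the curvature is $-i\kappa\omega$, we get $\nabla\xi_1=i(\alpha+\kappa\eta)\otimes\xi_1$. Also $\xi'=\pm e^{i\Theta}\xi_1$ for a globally defined function $\Theta$ with $|\Theta|\le c\varepsilon$. Thus $\alpha'-\alpha=d\Theta+\kappa\eta$, and so
$$\partial_t\eta=d(\Theta+h)+\kappa\eta.\tag{3.1}$$

*Step 2: the potential.* Define
$$u(a,t)=\int_0^te^{\kappa(t-s)}(\Theta+h)(a,s)\,ds.$$
Then $|u|\le ct$. For a path $\gamma$ from $a$ to $b$, equation (3.1) shows that
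$$e^{-\kappa t}\Big(\int_\gamma\eta_t-u(b,t)+u(a,t)\Big)$$
is independent of $t$. Since $\eta_t$ is closed, this quantity has absolute value at most $c(\sqrt t\,\ell_t[\gamma]+t)$. It vanishes because $F$ has short paths. Therefore $u$ is smooth, and
$$du=\eta,\qquad\partial_tu=\Theta+h+\kappa u.$$

*Step 3: the maximum principle.* Since $\omega$ is parallel, $\eta(Y)=\omega(\bar Y,V)$. Here $\bar Y$ is the average over $\tau$ of the Jacobi field $dG(Y)$, transported back to $\tau=0$. For unit $Y$,
$$\bar Y=dF(Y)+\tfrac12\nabla_YV+O(|V|^2).$$
In particular $|V|\le2|du|$ if $\varepsilon$ is small.

The derivative of the tensor $Y\mapsto\bar Y$ is $O(t^{-1/2})$. The tangential part of $\nabla V$ is $O(t^{-1/2}|V|)$, and $\omega$ vanishes on pairs of normal vectors. Differentiating $\eta$ therefore gives
$$\nabla^2u(Y',Y)=\omega(dF(Y),\nabla^\perp_{Y'}V)+O(t^{-1/2}|V|).$$
Up to an error of this size, the tangent plane of $F'$, transported back to $F$, is the graph of $J\nabla^2u$. Hence
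$$\Theta=\arg\det(I+i\nabla^2u)+O(t^{-1/2}|V|).$$

Now $\arg\det(I+i\nabla^2u)=a^{pq}\nabla_{pq}u$, where $a=\int_0^1(I+\tau^2(\nabla^2u)^2)^{-1}d\tau$ satisfies $0<a\le I$. Consequently
$$|\partial_tu-a^{pq}\nabla_{pq}u-\kappa u|\le ct^{-1/2}|du|.$$
The maximum principle on $[t_0,T]$ gives
$$\sup|u(\cdot,t)|\le e^{\kappa(t-t_0)}\sup|u(\cdot,t_0)|\le ct_0.$$
In the noncompact case it applies because $u$ is bounded and $e^{\Lambda t}(1+|F|^2)$ is a proper strict supersolution for large $\Lambda=\Lambda(t_0)$.

Letting $t_0\to0$ gives $u=0$, so $V=0$. Both flows have normal velocity, so $\psi_t$ is constant. ∎

The next statement passes from equality of blow-ups to equality of flows. Some care is needed because the flows are only immersed.

**Proposition 3.2.** *Let $F^j,\tilde F^j$ be $K$-tame flows on $(0,T_j]$, either in $\mathbb C^m$ with $T_j=1$, or in our compact subset of $X$ with $T_j\to0$. Suppose each $F^j$ has short paths.*

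*Suppose that along any subsequence, and for any choice of $t_j\le T_j$ and $x_j\in|F^j_{t_j}|\cup|\tilde F^j_{t_j}|$, the rescalings of $F^j_{t_j}$ and $\tilde F^j_{t_j}$ at $(x_j,\sqrt{t_j})$ subconverge smoothly to one and the same simple immersion $P$. Then $F^j=\tilde F^j$ for large $j$.*

*Proof.* An *$\varepsilon$-match of radius $\rho$* at $(a,t)$ is a smooth map $\psi$ from the $g_t$-ball $B(a,\rho\sqrt t)$ to the domain of $\tilde F^j$ such that $\tilde F^j_t\circ\psi=\exp_{F^j_t}V$. Here $V$ is normal and $t^{-1/2}|V|+|\nabla V|\le\varepsilon$. We make two observations.

(i) For each $\varepsilon>0$ and large $j$, there is an $\varepsilon$-match of radius 2 at every $(a,t)$. Otherwise we could rescale at a sequence of exceptions and contradict smooth convergence to a common limit.

(ii) If $\varepsilon_j\to0$, then $\varepsilon_j$-matches of radius 1 converge to the identity in any blow-up at their centres. Indeed, they are uniformly Lipschitz, and a subsequential limit $\psi$ satisfies $P\circ\psi=P$. So $b$ and $\psi(b)$ define the same germ for each $b$, and $\psi(b)=b$ because $P$ is simple.

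A small disc of $\tilde F^j_t$ meets an almost perpendicular normal fibre of $F^j_t$ at most once. By (ii), there is therefore $\varepsilon_0>0$ such that, for large $j$, all $\varepsilon_0$-matches of radius 1 at $(a,t)$ take the same value at $a$. Call this value $\psi^j_t(a)$.

By the implicit function theorem, an $\varepsilon_0/2$-match of radius 2 extends smoothly to nearby times on a slightly smaller ball. It then restricts to $\varepsilon_0$-matches of radius 1 at all nearby points. So $\psi^j$ is smooth in $(a,t)$ and each $\psi^j_t$ is a local diffeomorphism. By (i), the corresponding normal fields satisfy $\sup(t^{-1/2}|V|+|\nabla V|)\to0$.

For large $j$ each $\psi_t^j$ is bijective. Two points with the same image would have the same limit in a blow-up, by (ii), whereas matches are injective on balls of a uniform rescaled radius. A sequence of points outside the image is also impossible, since the maps converge to the identity near its limit.

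Now apply Proposition 3.1. ∎

**Lemma 3.3.** *(a) For each $K$ there is $K_1$ such that, for every $\mathbf E\in\bigcup_y\mathcal E_y(K)$, the flow $\sqrt t\,\mathbf E$ satisfies*
$$\ell_s[\gamma]\le K_1s^{-1/4}\qquad(0<s\le1)$$
*for all paths of $g_1$-length at most one. In particular it has short paths.*

*(b) Every tame flow that starts from $L$ and is modelled on an expander field has short paths.*

*Proof.* (a) The $T_yS$-factor is static, so it suffices to consider $F_t=\sqrt t\,E\circ\phi_t$ in $W_y$. Take $R$ from Lemma 2.4 with $\varepsilon=1/(4\sqrt m)$, and let $b=2\sqrt{mK}$.

Suppose first that $E\circ\gamma$ lies outside $B_{R+b}$. By (2.2), $F_t\circ\gamma$ lies outside $B_R$ for all $t\le1$. Along $\gamma$ we then have $\big|\partial_t\log|Y|_{g_t}\big|\le|H||A|\le1/4t$. So the $g_s$-length of $\gamma$ is at most $s^{-1/4}$.

Otherwise $F_t\circ\gamma$ lies in $B_{R'}$ for all $t\le1$, where $R'=R+2b+1$. For an endpoint $a$ of $\gamma$, the trajectory $\phi_t(a)$, $s\le t\le1$, has length on $E$ at most
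$$\int_s^1\frac{|F_t(a)|}{2t^{3/2}}\,dt\le R's^{-1/2}.$$
The path $\phi_s\circ\gamma$ is homotopic, with fixed endpoints, to the concatenation of $\gamma$ with these two trajectories. Since $g_s=s\,\phi_s^*g_1$, we obtain $\ell_s[\gamma]\le1+2R'$.

(b) We may assume $K_1\ge1$, so that (a) also holds for static planes. Fix $\vartheta\in(0,1)$ with $2K_1\vartheta^{1/4}\le\frac12$.

For all small $t$, every path of $g_t$-length at most $\sqrt t$ satisfies $\ell_{\vartheta t}[\gamma]\le2K_1\vartheta^{-1/4}\sqrt t$. To see this, rescale at a sequence of exceptions. The flows converge to a model, and the paths converge uniformly to a path of length at most one. A homotopy given by (a) has compact image, so it can be transplanted back, which is a contradiction.

Subdividing an arbitrary path now gives
$$\ell_{\vartheta t}[\gamma]\le2K_1\vartheta^{-1/4}(\ell_t[\gamma]+\sqrt t).$$
Thus $q(t)=\sqrt t\,\ell_t[\gamma]$ satisfies $q(\vartheta t)\le\frac12(q(t)+t)$, and $q(\vartheta^lt)\to0$ as $l\to\infty$. ∎

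**Proposition 3.4 (isolation).** *For each $K$ there is $\delta>0$ with the following property. Put*
$$\mathbf d(P,Q)=\max_{|z|\le1/\delta}\big|\operatorname{dist}(z,|P|)-\operatorname{dist}(z,|Q|)\big|.$$
*Let $y\in S$, let $\mathbf E\in\mathcal E_y(K)$, and let $F$ be a $K$-tame flow on $(0,1]$ starting from $\mathbf C_y$. If $\mathbf d(t^{-1/2}F_t,\mathbf E)\le\delta$ for all $t$, then $F_t=\sqrt t\,\mathbf E$.*

*In particular, distinct elements of $\mathcal E_y(K)$ are at $\mathbf d$-distance greater than $\delta$.*

*Proof.* Take counterexamples $\mathbf E_j,F^j$ with $\delta_j\to0$ and $y_j\to y$. We apply Proposition 3.2 to $\sqrt t\,\mathbf E_j$ and $F^j$. The former flows have short paths by Lemma 3.3.

Consider a sequence of rescalings as in that proposition. In the flat case, both slices converge to the same plane by Lemmas 2.1 and 2.2. In the edge case, up to translation, they converge to some $\mathbf E\in\mathcal E_y(K)$ and to the time-one slice $Q$ of a tame flow from $\mathbf C_y$. Here we use Lemma 2.2(b) to discard translations along $T_{y_j}S$. Since $\delta_j\to0$, we have $|Q|=|\mathbf E|$. By Lemma 2.5, $Q=\mathbf E$ is simple.

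So the flows coincide for large $j$, a contradiction. ∎

**Proof of Theorem A(2).** Restrict the two flows to $(0,1/j]$. All their blow-ups are the same models, whose slices are simple. By Lemma 3.3(b) and Proposition 3.2 the flows agree for a short time. They then agree as long as both exist, by uniqueness for smooth compact flows.

The set on which two expander fields agree is closed by continuity and open by Proposition 3.4. ∎

## 4. Classification

**Proof of Theorem B.** Let $F$ be $K$-tame and start from $C\subset\mathbb C^n$. By scaling we may take $T=1$. Put $U=x^\perp-2tH$, and choose $R$ by Lemma 2.4 so that $t|A|^2\le\frac18$ on $\Omega=\{|x|\ge R\sqrt t\}$.

*Step 1: after enlarging $R$, we have $|U|\le c|x|^{1/2}t^{1/4}$ on $\Omega$.*

By scaling it suffices to take $t=1$. Let $x\in|F_1|$ with $r=|x|$ large. Write $x=p+d\nu$, where $p$ is the nearest point of $C$, $\nu$ is a unit normal, and $0\le d\le2\sqrt{nK}$.

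Since $C$ is regular, the ball $B_\rho(p+\rho\nu)$ misses $C$ for $\rho=c^{-1}r$. By (2.4), $(\rho-d)^2\ge\rho^2-2n$, so $d\le c/r$.

Follow a geodesic of $F_1$ from $x$ with unit velocity $e$ for length $r^{-1/2}$. Its endpoint is $x+r^{-1/2}e+O(1/r)$. It lies within $O(1/r)$ of $C$, and hence within $O(1/r)$ of $T_pC$. So $e$ is within $O(r^{-1/2})$ of $T_pC$. Since $p\in T_pC$, this gives $|x^\perp|\le cr^{1/2}$. As $|H|\le c$, the claim follows.

*Step 2: Gaussian decay.*

Both $H$ and $x^\perp$ satisfy standard evolution equations. Combining them gives
$$\nabla_t^\perp U=\Delta^\perp U+\sum\langle U,A_{pq}\rangle A_{pq}.$$
Hence $(\partial_t-\Delta)|U|\le|A|^2|U|$ where $U\ne0$. So $t^{-1/8}|U|$ is a subsolution of the heat equation on $\Omega$ wherever it is positive.

The function $\Gamma(x,t)=t^{-n/2}e^{-|x|^2/4t}$ satisfies $(\partial_t-\Delta)\Gamma=|x^\perp|^2\Gamma/4t^2\ge0$ along any mean curvature flow. Therefore
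$$B(x,t)=\int_0^ts^b\,\Gamma(x,t-s)\,ds,\qquad b=\frac n2-\frac58,$$
is a positive supersolution away from $x=0$. It satisfies $B(x,t)=t^{3/8}B(x/\sqrt t,1)$. By Step 1 there is $c_1$ with $t^{-1/8}|U|\le c_1B$ on $\{|x|=R\sqrt t\}$.

For $\varepsilon>0$, consider on $\Omega$ the function
$$t^{-1/8}|U|-c_1B-\varepsilon\big(1+|x|^2+(2n+1)t\big).$$
By Step 1 it is negative for small $t$ and for large $|x|$. It is negative on the lateral boundary, and it is a strict subsolution wherever it is positive. So it is nowhere positive, and $|U|\le c_1t^{1/8}B$ on $\Omega$.

The substitution $\sigma=s/(1-s)$ gives
$$B(x,1)=e^{-|x|^2/4}\int_0^\infty\sigma^b(1+\sigma)^{-11/8}e^{-\sigma|x|^2/4}\,d\sigma\le c|x|^{-n-3/4}e^{-|x|^2/4}.$$
In the time variable $\tau=\log t$, the immersions $t^{-1/2}F_t$ have normal velocity $\hat U=H-x^\perp/2$, which corresponds to $-U/2\sqrt t$. We conclude that, for all $\tau\le0$,
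$$|\hat U|\le c|x|^{-n}e^{-|x|^2/4}\qquad\text{on }|x|\ge R.\tag{4.1}$$

*Step 3: some blow-up is an expander.*

For large $\rho$, let $\chi$ be a cutoff equal to 1 on $B_\rho$, supported in $B_{2\rho}$, with $|D\chi|\le2/\rho$. Let $\hat\mu_\tau$ be the area measure of $t^{-1/2}F_t$. The first variation formula gives
$$\frac d{d\tau}\int\chi e^{|x|^2/4}d\hat\mu_\tau=\int\big(\langle D\chi,\hat U\rangle-\chi|\hat U|^2\big)e^{|x|^2/4}d\hat\mu_\tau.$$
By (2.3), $\hat\mu_\tau(B_{2\rho})\le c\rho^n$. By (4.1), the first term on the right is therefore at most $c/\rho$. So for every $N$,
$$\int_{-N}^0\int_{B_\rho}|\hat U|^2\,d\hat\mu_\tau\,d\tau\le c(\rho)+\frac{cN}\rho.$$
Take $\rho=j^2$ and let $N\to\infty$. We find $\tau_j\le-j$ with
$$\int_{\tau_j-j}^{\tau_j}\int_{B_{j^2}}|\hat U|^2\,d\hat\mu_\tau\,d\tau\le\frac{2c}j.$$
Put $t_j=e^{\tau_j}$. By Lemma 2.1, the rescalings of $F$ at $(0,\sqrt{t_j})$ subconverge on $(0,1]$ to a $K$-tame flow from $C$ with $U=0$. This limit is $\sqrt t\,E$ for an expander $E$ for $C$.

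*Step 4: the flow equals $\sqrt t\,E$.*

Take $\delta$ and $\mathbf d$ from Proposition 3.4, and put $D(t)=\mathbf d(t^{-1/2}F_t,E)$. It suffices to show that $D\le\delta$ on $(0,1]$.

If this fails, then for large $j$ there is a first time $t'_j>t_j$ with $D(t'_j)=\delta$. Fix $t\in(0,1]$. The time $tt'_j$ lies either in $[t_j,t'_j]$, where $D\le\delta$, or in $[tt_j,t_j]$, where $D\to0$ uniformly.

So a limit of the rescalings at $(0,\sqrt{t'_j})$ satisfies the hypothesis of Proposition 3.4 and equals $\sqrt t\,E$. This contradicts $D(t'_j)=\delta$. ∎

For a flow in $X$, let $P(y,t)\subset T_yX$ be the image of $|F_t|\cap\bar B_{\rho_0}(y)$ under $t^{-1/2}\exp_y^{-1}$, where $\rho_0$ is small and fixed. We identify nearby tangent spaces by parallel transport. If $|F_t|$ is within Hausdorff distance $c\sqrt t$ of $L$, then $P(y,t)$ is $\mathbf d$-continuous in $(y,t)$ for small $t$.

**Proof of Theorem A(3).** Let $F$ be $K$-tame, and fix $y_0\in S$. By Lemmas 2.1–2.3 and Theorem B, every sequence $(y_j,t_j)\to(y_0,0)$ has a subsequence along which the rescaled slices converge smoothly to an element of $\mathcal E_{y_0}(K)$.

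So on a small connected set of the form $\{d(y,y_0)<\varepsilon,\ 0<t<\varepsilon\}$, the set $P(y,t)$ is within $\delta/3$ of $\mathcal E_{y_0}(K)$. Distinct elements of $\mathcal E_{y_0}(K)$ are more than $\delta$ apart. By connectedness, $P(y,t)$ stays near a single element $\mathbf E_{y_0}$, which is then the only possible limit.

It remains to check continuity. Given $y_j\to y_0$, choose $t_j\to0$ with $\mathbf d(P(y_j,t_j),\mathbf E_{y_j})\to0$. Any smooth subsequential limit of $\mathbf E_{y_j}$ lies in $\mathcal E_{y_0}(K)$ at $\mathbf d$-distance zero from $\mathbf E_{y_0}$. Hence it equals $\mathbf E_{y_0}$. ∎

## 5. Lagrangian smoothings

**Proposition 5.1.** *Given an expander field, there are $s_j\to0$ and smooth compact Lagrangian immersions $N_j$, with $|N_j|$ within Hausdorff distance $c\sqrt{s_j}$ of $L$, such that the following hold.*

*(a) Whenever $(x_j,\sqrt{s_j})$ is a convergent sequence as in Lemma 2.3, the rescalings of $N_j$ converge smoothly to the time-one slice of its model.*

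*(b) Suppose $r_j/\sqrt{s_j}\to\infty$, and the rescalings of $L$ at $(x_j,r_j)$ converge to $Z$ as in Lemma 2.3. Then the upper limit of the rescaled area measures of $N_j$ is at most $\mathcal H^m|_Z$. The same holds without rescaling, with $Z=L$.*

*Both statements also hold along subsequences.*

We first build an almost Lagrangian smoothing. We then show that $\omega$ has a small primitive on it, and correct it by Moser's method.

**Averaging submanifolds.** We use a device from [FMN]. Suppose the Hessian of a function $f$ has no eigenvalue $\frac12$. Let $Q_f$ be its spectral projection onto the eigenvalues above $\frac12$, and call $\{Q_f\nabla f=0\}$ the *valley* of $f$.

For a smooth embedded submanifold $P$ of Euclidean space, let $f_P=\frac12\operatorname{dist}(\cdot,P)^2$ on a thin tube. Then $Q_{f_P}\nabla f_P=\nabla f_P$ is a section of the bundle $\operatorname{im}Q_{f_P}$ that vanishes exactly on $P$, and transversally.

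By the implicit function theorem, if $f\to f_P$ smoothly and the metric converges smoothly to the Euclidean one, then the valleys converge smoothly to $P$ on compact sets. They depend smoothly on any parameters in $f$.

*Proof of Proposition 5.1.*

*Step 1: smoothing in the parameter $y$.*

Consider a continuous family of smooth embedded submanifolds $P_y$ in the fibres of a Euclidean vector bundle over $S$. It can be approximated by a smooth family, on compact sets and in any $C^l$ norm. Indeed, take the valley of $\sum_a\chi_a(y)f_{P_{y_a}}$, where $\chi_a$ is a fine partition of unity on $S$ and $P_{y_a}$ is transported to the fibre over $y$. This applies directly to the links of the cones.

The expanders are only immersed, so we lift them first. Let $\Pi$ denote orthogonal projection onto the tangent space of $E_y$, and regard its derivatives as tensors on $W_y$. For each $R$ there is $l$ such that
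$$(E_y,\Pi,\nabla\Pi,\dots,\nabla^l\Pi)$$
is injective on $E_y^{-1}(\bar B_R)$ for every $y$. Otherwise, compactness and the curvature bound would give two distinct points of some $E_y$ with the same infinite jet, contradicting Lemma 2.5.

Smooth these embedded lifts and project back to $W_y$. For each $j$ we obtain a smooth family $E^j_y$ of immersions, proper over $B_{4j}$, that is as close as we wish to $E_y$ there in $C^j$. It need not be Lagrangian.

*Step 2: primitives near $S$.*

Since $S$ is isotropic, the radial homotopy in a tubular neighbourhood gives a one-form $\lambda$ with $d\lambda=\omega$ and $|\lambda|\le c\,d(\cdot,S)$. Write points of $T_yX$ as $v+v'+w\in T_yS\oplus JT_yS\oplus W_y$. Under rescaling at $(y,\rho)$, the forms $\rho^{-2}\lambda$ converge as $\rho\to0$ to
$$\lambda_0=\omega(v',dv)+\tfrac12\omega(w,dw).$$
The form $\lambda_0$ vanishes on $\mathbf C_y$. By (2.1) and the expander equation,
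$$\mathbf E_y^*\lambda_0+\alpha=0.\tag{5.1}$$

We claim that near $S$,
$$\lambda|_{L\setminus S}=d\beta\qquad\text{with}\qquad\beta=o\big(d(\cdot,S)^2\big).\tag{5.2}$$
Let $\Sigma$ be the total space of a smooth family of submanifolds of the unit spheres of $W_y$, close to the links. By Definition 1, near $S$ the set $L\setminus S$ is a normal graph with small gradient over $\{\exp_y(\rho w):(y,w)\in\Sigma\}$. Its height is a small multiple of $\rho$.

This gives a $C^1$ parametrisation $\Psi$ of $L\setminus S$ near $S$ by $\Sigma\times(0,\rho_1)$. Its differential is bounded in the product metric, and $d(\Psi(q,\rho),S)$ is comparable to $\rho$. Since $\lambda_0$ vanishes on the cones, $\Psi^*\lambda=o(\rho)$.

Define $\beta(q,\rho)=\int_0^\rho\Psi^*\lambda(\partial_\rho)\,d\rho$. Apply Stokes' theorem to the strip between any path and its copy with $\rho$ multiplied by $\varepsilon$. Since $\Psi^*\omega=0$, letting $\varepsilon\to0$ gives $d\beta=\Psi^*\lambda$. This proves (5.2).

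*Step 3: an almost Lagrangian smoothing.*

Let $I_j$ be the immersion $(y,w)\mapsto\exp_y(\sqrt{s_j}\,w)$, for $w\in E^j_y\cap B_{4j}$. Until the end of Step 5 we work in $X_j=(X,g/s_j)$. We divide $\omega,\lambda,\beta$ by $s_j$ without changing notation, and write $r$ for the distance to $S$ in $X_j$.

For fixed $j$, as $s_j\to0$, the immersion $I_j$ seen from $y$ converges smoothly to $T_yS\times E^j_y$, uniformly in $y$. We may therefore choose first $E^j$, and then $s_j$ with $j\sqrt{s_j}\to0$, so that the following hold on $\{r<4j\}$.

- Seen from any $y\in S$, on the ball of radius $5j$, the immersion $I_j$ is $1/j$-close to $\mathbf E_y$ in $C^j$.
- On the same balls, where $r\ge1$, the set $L$ is $1/j$-close to $\mathbf C_y$ in $C^1$.
- By (5.1) and (5.2),
$$|I_j^*\lambda+\alpha|\le1/j,\qquad|\beta|\le1.\tag{5.3}$$

Take any sequence of points of $L$ or $I_j$ with $j/4\le r\le7j/2$. By Lemmas 2.1–2.3, around these points $I_j$ and $L$ subconverge to the same plane, smoothly and in $C^1$ respectively.

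Choose a maximal 1-separated set $\{x_a\}$ in $L\cap\{r\ge2j\}$. Let $D_a$ be the exponential image of the ball of radius 10 in $T_{x_a}L$. On the part of the 1-neighbourhood of $L$ where $r>j/2$, take a partition of unity $\chi_0,\chi_a$ with uniformly bounded derivatives. We require $\chi_0$ to be supported in $\{r<3j\}$ and $\chi_a$ in $B_3(x_a)$. Put
$$f=\chi_0f_{I_j}+\sum_a\chi_af_{D_a}.$$

In every pointed limit in this region, all the submanifolds involved converge to the same plane as $L$. So the valley of $f$ is a smooth submanifold that converges smoothly to that plane. It coincides with $I_j$ where $j/2<r<3j/2$.

Together with the inner part of $I_j$, the valley defines a smooth compact immersion $N'_j$. It satisfies (a) and the Hausdorff bound. By (a), the $N'_j$ have uniformly bounded geometry, and $N_j'^*\omega\to0$ in every $C^l$. In particular they are totally real, and $\alpha\to0$ uniformly on $\{r\ge j/3\}$.

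*Step 4: a small primitive.*

Over $\{r>j/3\}$, the set $L$ is a normal graph over $N'_j$ whose $C^1$ norm tends to zero. Let $p$ be the corresponding map into $L$. Let $\mathcal I$ be the homotopy operator of the geodesic homotopy from $p$ to $N'_j$, so that $N_j'^*-p^*=d\mathcal I+\mathcal Id$ in the weak sense.

Since $p^*\omega=0$, we have $d\mathcal I\omega=N_j'^*\omega$. Moreover $\|\mathcal I\omega\|_{C^0}\to0$. Where $j/3<r\le j$,
$$N_j'^*\lambda=\mathcal I\omega+db,\qquad b=\beta\circ p+\mathcal I\lambda=o(j).$$

Let $\chi$ be a cutoff equal to 1 for $r\le j/2$ and to 0 for $r\ge j$, with $|d\chi|\le3/j$. Consider the continuous one-form
$$\sigma_j=\chi\,(N_j'^*\lambda+\alpha)+(1-\chi)(\mathcal I\omega+\alpha)+b\,d\chi.$$
Each of its three terms tends to zero uniformly, the first by (5.3).

The form $\sigma_j-\alpha$ equals $N_j'^*\lambda$ where $r<j/2$, and equals $\mathcal I\omega+d(\chi b)$ where $r>j/3$. The Einstein constant of $X_j$ is $\kappa s_j$. So (2.1) gives, weakly,
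$$d\sigma_j=(1-\kappa s_j)\,N_j'^*\omega.$$

We now regularise. Let $\square=dd^*+d^*d$ on $N'_j$, and put
$$\tilde\sigma_j=\frac{e^{-\square}\sigma_j}{1-\kappa s_j}+\int_0^1d^*e^{-\tau\square}(N_j'^*\omega)\,d\tau.$$
Then $d\tilde\sigma_j=N_j'^*\omega$. Under bounded geometry, $e^{-\square}$ is uniformly bounded from $C^0$ to $C^l$, and $e^{-\tau\square}$ is uniformly bounded on $C^l$ for $\tau\le1$. Hence $\tilde\sigma_j\to0$ in every $C^l$.

*Step 5: the correction.*

Work on a normal disc bundle of $N'_j$ of fixed small radius, with projection $\pi$. For large $j$ the forms
$$\omega_\tau=\exp^*\omega-\tau\,d\pi^*\tilde\sigma_j,\qquad0\le\tau\le1,$$
are symplectic, and the zero section is Lagrangian for $\omega_1$.

Define $Y_\tau$ by $\iota_{Y_\tau}\omega_\tau=\pi^*\tilde\sigma_j$. Its flow $\Phi_\tau$ is defined near the zero section, tends to the identity in every $C^l$, and satisfies $\Phi_\tau^*\omega_\tau=\omega_0$.

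Let $N_j$ be the restriction of $\exp\circ\,\Phi_1^{-1}$ to the zero section. It is Lagrangian, and it still satisfies (a) and the Hausdorff bound.

*Step 6: area.*

Return to the metric $g$, and fix $\varepsilon>0$. By (a) there is $R$ such that, for large $j$, the part of $N_j$ outside the $R\sqrt{s_j}$-tube about $S$ maps injectively into $L$ along its normals. This map moves points by at most $\sqrt{s_j}$ and changes area by a factor of at most $1+\varepsilon$.

Inside the tube, (a) bounds the area in each ball of radius $\sqrt{s_j}$ by $cs_j^{m/2}$. So the area of $N_j$ in the intersection of the tube with a ball of radius $\rho\ge\sqrt{s_j}$ is at most $c(R)\rho^ks_j^{(m-k)/2}$. This is $o(\rho^m)$ when $\rho/\sqrt{s_j}\to\infty$. Letting $\varepsilon\to0$ gives (b). ∎

## 6. Existence and applications

**Proof of Theorem A(1).** Let $K=1+\sup_y\sup|A_{E_y}|^2$, and take $\delta$ and $\mathbf d$ from Proposition 3.4. Let $F^j$ be the smooth flow with $F^j_{s_j}=N_j$. Define $P_j(y,t)$ as in Section 4, and put
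$$D_j(t)=\max_{y\in S}\mathbf d(P_j(y,t),\mathbf E_y).$$
By Proposition 5.1(a), at $t=s_j$ we have $t\max|A|^2\le K-1+o(1)$ and $D_j=o(1)$.

Fix a small $T_0>0$. Let $t_j$ be the first time at which
$$t\max|A|^2=K\qquad\text{or}\qquad D_j(t)=\delta,\tag{6.1}$$
and put $t_j=T_0$ if this does not happen earlier. By (2.2) and the curvature bound, $F^j$ exists on $[s_j,t_j]$ and stays within Hausdorff distance $c\sqrt t$ of $L$.

We claim that $\liminf t_j>0$. Suppose instead that $t_j\to0$ along a subsequence. Rescale at $(x_j,\sqrt{t_j})$, where $x_j$ is the point of the flow, or of $S$, at which (6.1) is attained. Pass to a subsequence as in Lemma 2.3 along which $s_j/t_j\to s_\infty\in[0,1]$. We show that the rescaled slices at time one converge smoothly to the slice of the model.

- If $s_\infty>0$, Proposition 5.1(a) gives uniform bounds on all derivatives of $A$ up to the initial time. It also shows that the initial slices converge to the model at time $s_\infty$. The limit flow has bounded curvature, so it is the model by [CY]. When $s_\infty=1$ the conclusion follows directly from the derivative bounds.
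- If $s_\infty=0$, Proposition 5.1(b) and Lemma 2.1 give a $K$-tame limit starting from the blow-up of $L$. In the flat case it is the static plane, by Lemma 2.2. In the edge case we may recentre at points $y_j\to y$ of $S$. The bound $D_j\le\delta$ and continuity of the field show that the limit satisfies the hypothesis of Proposition 3.4. So it is $\sqrt t\,\mathbf E_y$.

The model has $|A|^2\le K-1$ at time one, and in the edge case its slice is $\mathbf E_y$. This contradicts (6.1) and proves the claim.

So for some $T>0$ and all large $j$, the flows exist on $[s_j,T]$ with $|A|^2\le K/t$ and $D_j\le\delta$. By Proposition 5.1(b) and Lemma 2.1, they subconverge to a $K$-tame flow starting from $L$.

This flow satisfies $\mathbf d(P(y,t),\mathbf E_y)\le\delta$ for all $y$ and $t$. By Proposition 3.4, each of its blow-ups at points $y_j\to y$ of $S$ is $\sqrt t\,\mathbf E_y$. So it is modelled on the field. ∎

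**Proof of Theorem A(4).** Suppose $t_j\to0$ and $x_j\in|F_{t_j}|$ converge to $x\in L\setminus S$. The blow-up at $(x_j,\sqrt{t_j})$ is a plane parallel to $T_xL$. So in a small coordinate cylinder about $x$, the immersion $F_t$ covers a disc in $T_xL$ for small $t$. The degree is one by the area condition.

Thus $F_t$ is the graph of a function $v(\cdot,t)$ that converges in $C^1$ to the graph function of $L$. The area condition also excludes concentration on $S$, which gives varifold convergence.

The function $v$ solves a system
$$\partial_tv=a^{pq}(x,v,Dv)\,\partial_{pq}v+b(x,v,Dv)$$
with scalar principal part and coefficients continuous up to $t=0$. If $L$ is smooth near $x$, the linear $L^p$ theory applied to each component makes $Dv$ Hölder continuous up to $t=0$. Schauder estimates then give smoothness up to $t=0$.

Finally, suppose $F_{t_j}$ has a double point for a sequence $t_j\to0$. By the curvature bound, its two preimages are at intrinsic distance at least $c^{-1}\sqrt{t_j}$. So some model has a double point, which is impossible if all $E_y$ are embedded. ∎

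**Proof of Corollary 2.** Here $n=1$, and $C_y$ is a finite union of distinct rays. Every complete expanding curve in the plane is embedded and asymptotic to two distinct rays. Any two distinct rays are joined by exactly one such curve, which depends continuously on them [SS, MS]. Along the curve $|A|e^{|x|^2/4}$ is constant, so $|A|$ is at most half the distance from the curve to the origin.

By Lemma 2.4, an expander for $C_y$ uses each ray exactly once. So expanders correspond to partitions of the rays into pairs, and expander fields correspond to locally constant partitions. Apply Theorem A. ∎

**Proof of Corollary 1.** A clean double intersection satisfies Definition 1. For $n=1$ use the curves above. For $n\ge2$, the expanders of [JLT, Theorems C and D] are
$$\{(z_1(s)x_1,\dots,z_n(s)x_n):s\in\mathbb R,\ x\in S^{n-1}\},$$
where $a\in(0,\infty)^n$ and
$$z_l(s)=\sqrt{a_l^{-1}+s^2}\,\exp\Big(i\int_{-\infty}^s\frac{d\sigma}{(a_l^{-1}+\sigma^2)\sqrt{Q(\sigma)}}\Big),\qquad Q(\sigma)=\frac{e^{\sigma^2/2}\prod_p(1+a_p\sigma^2)-1}{\sigma^2}.$$
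The angle $\phi_l$ is the total change of $\arg z_l$. By those theorems, $a\mapsto\phi$ is a diffeomorphism onto $\{\phi_l>0,\ \sum\phi_l<\pi\}$.

This map commutes with permutations, so $\phi_l=\phi_p$ implies $z_l=z_p$. The expander therefore depends only on the ordered pair of planes, and not on the diagonalising basis. The formula shows that it depends continuously on the pair, with uniformly bounded curvature on compact sets of pairs.

Use these expanders on $S_0$, and the disjoint union of the two planes on $S\setminus S_0$. This is an expander field, and Theorem A applies. ∎

**Proof of Corollary 3.** We use White's local regularity theorem [W] in the following form. If smooth flows converge as Brakke flows to a limit whose Gaussian density at a point is at most one, then their curvatures are uniformly bounded near that point.

Suppose $t_j|A|^2\to\infty$ at points $x_j\in|F_{t_j}|$. Then $t_j\to0$, and (2.3) gives $d(x_j,L)=O(\sqrt{t_j})$. Rescale at $(x_j,\sqrt{t_j})$ and pass to a limit Brakke flow.

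In the edge case, the limit is by hypothesis a translate of the embedded flow $\sqrt t\,\mathbf E_y$. In the flat case, its initial measure is at most that of a plane by (2.3), so its densities are at most one by Huisken's monotonicity formula. Both cases contradict White's theorem.

So $F$ is tame. By Theorem A(3) it is modelled on a field, which equals $(E_y)$ by Lemma 2.5. Theorem A(2) completes the proof. ∎
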